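\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\yes}{\textbf{YES}}
\newcommand{\no}{\textbf{NO}}
\newcommand{\lin}{\textsf{LIN}}
\newcommand{\ins}{\mathsf{in}}
\newcommand{\one}{\mathbf{1}}

\title{Streaming complexity of detecting planted CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many random constraints a streaming algorithm with $s$ bits of space must read to detect a planted assignment on $n$ variables. The answer is governed by the lowest Fourier degree $t$ of the planting. For Goldreich's generator and $s=n^{\sigma}$, Garg, Kothari and Raz showed that about $n^{(1-\sigma)t/36}$ constraints are needed. A bound of about $n^{(1-\sigma)t/2}$ was known for XOR.

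We prove that every Boolean planted CSP requires $\Omega(\max\{(n/s)^t,\ n(n/s)^{t-2}\})$ constraints. We also give an algorithm that uses $n^{o(1)}\cdot\max\{(n/s)^t,\ n(n/s)^{t(t-2)/(t-1)}\}$ constraints. These bounds determine the optimal exponent of $n$ for $s\le n^{1/t}$, and determine it to within an additive $1/2$ for all $s=n^\sigma$ with $\sigma<1$.

For sparse linear equations over sufficiently large fields, with space counted in field elements, we close the remaining gap: the exponent of our algorithm is optimal for every $\sigma\in(0,1)$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the tradeoff between space and samples for detecting a planted solution in a random constraint satisfaction problem (CSP). We describe the problem and the model first, and review what was known in Section~\ref{sec:prev}.

\paragraph{Planted CSPs:} A \emph{planted CSP} $\cP$ of arity $k$ assigns to each $z\in\{\pm1\}^k$ a distribution $\cP(\cdot\mid z)$ on a finite set of labels. Let $\nu$ be the distribution of the label when $z$ is uniform. A \emph{sample} is a pair $(S,y)$, where $S$ is a uniformly random tuple of $k$ distinct elements of $[n]$. In the \yes{} case, a uniform $x\in\{\pm1\}^n$ is drawn once and each sample has $y\sim\cP(\cdot\mid x_S)$. In the \no{} case, each sample has $y\sim\nu$.

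The \emph{complexity} of $\cP$ is the least $t$ such that the label is not independent of some $t$ of the $k$ input bits \cite{FPV18}. Throughout, $\cP$ is fixed and $t\ge2$. Noisy XOR and planted $k$-SAT are examples. So is Goldreich's generator \cite{Gol00}, whose label is a balanced predicate of $x_S$. Its complexity is the lowest degree in the Fourier expansion of the predicate.

\paragraph{Streaming algorithms:} An algorithm reads $m$ independent samples, one at a time, and keeps $s$ bits between samples. It has no other access to the tuples $S$, and its running time is unrestricted. Its \emph{advantage} is the absolute difference between its acceptance probabilities in the two cases. For $\sigma\in(0,1)$, the \emph{sample exponent} $\mu_\cP(\sigma)$ is the infimum of all $\mu$ such that $n^\sigma$ bits and $n^\mu$ samples give advantage $1/3$ for all large $n$.

\subsection{Previous work}\label{sec:prev}

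Without a space bound, $O(n)$ samples suffice. With a time bound, about $n^{t/2}$ samples are needed by statistical query algorithms \cite{FPV18}, and sum-of-squares refutation has the same threshold \cite{KMOW17}.

Garg, Kothari and Raz \cite{GKR20} studied the space-bounded question for Goldreich's generator in exactly the model above. Building on time-space tradeoffs for learning \cite{Raz19}, they proved $\mu_\cP(\sigma)\ge(1-\sigma)t/36$. Dai, Tessaro and Zhang \cite{DTZ20} proved a bound of about $(n/s)^{t/2}$ for XOR, in a variant where indices may repeat. Neither bound is superlinear in $n$ when $\sigma\ge1-2/t$. In the other direction, one can store the samples whose $t$ relevant indices fall in a fixed set of about $s$ variables. This gives $\mu_\cP(\sigma)\le t(1-\sigma)+\sigma$. We are not aware of better bounds in either direction.

A separate line of work proves space lower bounds for approximating CSPs; see \cite{KKS15,KK19} and, most recently, \cite{FMW26,STV26}. Its hard instances have $O(n)$ constraints. Our starting point is the paper of Saxena, Singer, Sudan and Velusamy \cite{SSSV23} in this line, which treats randomly ordered constraints by making them independent. Tradeoffs for other planted structures, such as bicliques and sparse principal components, appear in \cite{GHPS26}.

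\subsection{Main results}

Our bounds involve the function
\[
\mu^*(\sigma)=\max\Big\{t(1-\sigma),\ 1+\frac{t(t-2)}{t-1}(1-\sigma)\Big\}.
\]
The first term is the larger one exactly when $\sigma<1/t$.

\subsubsection{Positive results}

\begin{theorem}\label{thm:intro-alg}
Every planted CSP of complexity $t$ has $\mu_\cP(\sigma)\le\mu^*(\sigma)$ for all $\sigma\in(0,1)$.
\end{theorem}

This improves on $t(1-\sigma)+\sigma$ for every $\sigma$. It follows from Theorem~\ref{thm:alg}, proved in Section~\ref{sec:alg}.

\subsubsection{Negative results}

\begin{theorem}\label{thm:intro-lb}
For every planted CSP of complexity $t$ there is a constant $C$ such that, for $k\le s\le n/C$, an algorithm with $s$ bits of space and advantage $1/3$ needs
\[
m=\Omega\big(\max\{(n/s)^t,\ n(n/s)^{t-2}\}\big)
\]
samples.
\end{theorem}

Theorem~\ref{thm:lb} in Section~\ref{sec:lb} gives a version with explicit bounds on the advantage. For Goldreich's generator with $t\ge3$, it says that an output of length $n^{t/2}$ fools $o(\sqrt n)$ space. More generally, for $0<\delta\le t/2-1$, an output of length $n^{1+\delta}$ fools $o(n^{1-\delta/(t-2)})$ space. Comparing the two theorems gives the following.

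\begin{corollary}
If $\sigma\le1/t$ or $t=2$, then $\mu_\cP(\sigma)=\mu^*(\sigma)$. In all cases,
$0\le\mu^*(\sigma)-\mu_\cP(\sigma)\le\frac{t-2}{2(t-1)}<\frac12$.
\end{corollary}

\subsubsection{Tight results over large fields}

In the problem $\lin_{t,q}$, a sample is a triple $(S,a,b)$. Here $S$ is a uniform tuple of $t$ distinct indices and $a\in\F_q^t$ is uniform. In the \yes{} case $b=\langle a,x_S\rangle$ for a hidden uniform $x\in\F_q^n$. In the \no{} case $b$ is uniform. We count space in \emph{words} of $\log_2q$ bits. The algorithm may use these bits arbitrarily; it need not be linear.

\begin{theorem}\label{thm:intro-field}
Let $t\ge2$ and $\sigma\in(0,1)$, and suppose $\log_2q\ge n^{t+1}$. With $n^\sigma$ words of space, the sample exponent of $\lin_{t,q}$ is exactly $\mu^*(\sigma)$.
\end{theorem}

The upper bound holds over every finite field and is part of Theorem~\ref{thm:alg}. The lower bound is Theorem~\ref{thm:field}, proved in Section~\ref{sec:field}.

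We leave two things unresolved. For Boolean CSPs with $t\ge3$ and $\sigma>1/t$, our bounds do not meet. Also, the lower bound in Theorem~\ref{thm:intro-field} needs fields of exponential size, and we do not know whether it holds for $q=n^{O(1)}$.

\subsection{Technical contributions}

\subsubsection{Positive results}

The algorithm of \cite{SSSV23} lets the beginning of a random stream choose a few variables, and then watches those variables. We apply this idea repeatedly. Start with a small \emph{core} of variables. A sample with $t-1$ watched variables expresses one more variable in terms of the core, so we begin to watch that one as well. A core of size $c$ keeps growing, as in bootstrap percolation, provided $m(c/n)^{t-1}\gg c$.

Once about $s$ variables are watched, a sample falls entirely among them with probability about $(s/n)^t$. Such a sample is an equation on the core, and somewhat more than $c$ equations reveal whether there is a solution. Balancing the two requirements on $c$ gives $\mu^*$.

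\subsubsection{Negative results}

The lower bound of \cite{SSSV23} expands the algorithm's knowledge of $x$ in the Fourier basis. Independence properties of the constraints remove some terms, hypercontractivity bounds the rest, and the advantage is summed over constantly many blocks of random hyperedges. We use these ingredients on polynomially many single hyperedges, with two changes.

First, we sum a $\chi^2$ distance, where \cite{SSSV23} sums total variation distances. This gives the exponent $t$ in place of $t/2$. Per-sample information bounds of this kind appear in \cite{DGKR19}. To keep the $\chi^2$ distance under control we truncate states, in the spirit of \cite{Raz19}.

Second, we use hypercontractivity only at levels above about $s^2/n$. At lower levels it is too weak, and we follow the Fourier weight as it moves between levels. Inductions over levels go back to \cite{KK19}, and our normalization is the one natural for Kikuchi matrices \cite{WEM19}.

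Over large fields we replace Fourier weight by entropy. Call a sample \emph{closing} if it falls inside the set of variables that the algorithm currently watches. We show that only closing samples can reduce the number of degrees of freedom of a large set of variables below a threshold. Small sets are controlled by hypergraph expansion. The watched set of an arbitrary algorithm is defined by a minimization, similar to the density restoration of \cite{GLMWZ16}.

\section{Preliminaries}

\subsection{Definitions}

A deterministic algorithm with $s$ bits has at most $2^s$ states at each time. It starts in a fixed state $M_0$, and $M_{\tau+1}$ is a function $\delta_\tau$ of $M_\tau$ and the next sample. Its output is a function of $M_m$. A randomized algorithm is a distribution over deterministic ones, so lower bounds need only treat the latter.

For a tuple $S$ and a set $T$ of positions, $S_T$ is the set of entries of $S$ in those positions. We also write $S$ for the set of all its entries.

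We assume $\nu(y)>0$ for every label and write $\cP(y\mid z)=\nu(y)(1+P_y(z))$. Then $\E_{y\sim\nu}P_y(z)=0$ for every $z$. Complexity $t$ means that $\widehat{P_y}(T)=0$ for all $y$ and all $|T|<t$, and that some coefficient with $|T|=t$ is nonzero.

\subsection{Analytical tools}

\subsubsection{Fourier analysis and concentration}

For $g:\{\pm1\}^n\to\mathbb R$, let $\widehat g(A)=\E_x[g(x)\prod_{i\in A}x_i]$. Norms of such functions are taken under the uniform measure.

\begin{lemma}[Hypercontractivity; see {\cite[Chapters 9--10]{OD14}}]\label{lem:hc}
For $0\le\rho\le1$, we have $\sum_A\rho^{|A|}\widehat g(A)^2\le\|g\|_{1+\rho}^2$.
\end{lemma}

We use the Azuma--Hoeffding inequality in the following form. If $X_1,\dots,X_N\in[-1,1]$ are revealed in order, their average is within $\lambda$ of the average of their conditional means, except with probability $2\exp(-\lambda^2N/8)$.

\subsubsection{Pointwise entropy}

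For finitely valued random variables $Y,Z$, let $\imath(Y\mid Z)$ be the random variable $-\log_q\Pr[Y=y\mid Z=z]$, evaluated at the realized pair $(y,z)$. It is nonnegative, and Bayes' rule gives
\begin{equation}\label{eq:bayes}
\imath(Y\mid Z,Z')=\imath(Y\mid Z)+\imath(Z'\mid Z,Y)-\imath(Z'\mid Z).
\end{equation}

\begin{lemma}\label{lem:point}
Let $\eta\ge\log_q2$. Each of the following fails with probability at most $q^{-\eta}$.
\begin{enumerate}
\item If $Z$ is a function of $Z'$, then $\imath(Y\mid Z)\ge\imath(Y\mid Z')-\eta$.
\item If $Y$ takes at most $K$ values, then $\imath(Y\mid Z)\le\log_qK+\eta$.
\item If $Y\in\F_q^t$, and $a\in\F_q^t$ is uniform and independent of $(Y,Z)$, then
$\imath(\langle a,Y\rangle\mid Z,a)\ge\min\{1,\imath(Y\mid Z)\}-2\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three follow from Markov's inequality. For the first, the ratio $q^{\imath(Y|Z')-\imath(Y|Z)}$ has mean at most $1$. For the second, $q^{\imath(Y|Z)}$ has mean at most $K$.

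For the third, fix $Z=z$ and $Y=y$, and let $\pi$ be the law of $Y$ given $Z=z$. The quantity $\sum_{y'}\pi(y')\one[\langle a,y'-y\rangle=0]$ has mean at most $\pi(y)+1/q\le2\max\{\pi(y),1/q\}$ over $a$.
\end{proof}

We also need the leftover hash lemma \cite{ILL89} for measures of mass less than one.

\begin{lemma}\label{lem:lhl}
Let $\pi$ be a nonnegative measure on $\F_q^t$ with total mass $w\le1$ and with all point masses at most $q^{-1-\gamma}$. Let $\pi_a$ be its image under $y\mapsto\langle a,y\rangle$. Then $\E_a\sum_b|\pi_a(b)-w/q|\le q^{-\gamma/2}$.
\end{lemma}

\begin{proof}
Distinct points collide with probability $1/q$. Hence $\E_a\sum_b(\pi_a(b)-w/q)^2\le\sum_y\pi(y)^2\le q^{-1-\gamma}$. Now apply Cauchy--Schwarz.
\end{proof}

\section{Algorithms for planted CSPs}\label{sec:alg}

This section proves the following theorem.

\begin{theorem}\label{thm:alg}
Let $\sigma\in(0,1)$ and $\mu>\mu^*(\sigma)$. Every planted CSP of complexity $t$ can be detected with advantage $1-o(1)$ using $n^\sigma$ bits and $n^\mu$ samples. The same holds for $\lin_{t,q}$ with $n^\sigma$ words, for every $q$.
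\end{theorem}

We first choose the sizes of the successive watched sets.

\begin{lemma}\label{lem:params}
There are constants $G$ and $0<\theta_0<\dots<\theta_G<\sigma$ such that
\[
\theta_{g+1}+(t-1)(1-\theta_g)<\mu\quad(0\le g<G),\qquad\theta_0+t(1-\theta_G)<\mu.
\]
\end{lemma}

\begin{proof}
By continuity, choose $\theta_G\in(0,\sigma)$ with $\mu>\mu^*(\theta_G)$. Let $\psi(\theta)=\mu-1-(t-2)(1-\theta)$, which is nondecreasing. The first condition reads $\theta_{g+1}-\theta_g<\psi(\theta_g)$.

Put $\theta'=\mu-t(1-\theta_G)>0$. From $\mu>\mu^*(\theta_G)$ we get $\psi(\theta_G)>0$ and
\[
\psi(\theta')=(t-1)(\mu-1)-t(t-2)(1-\theta_G)>0.
\]
So some $\theta_0\in(0,\min\{\theta_G,\theta'\})$ has $\psi(\theta_0)>0$. Go from $\theta_0$ to $\theta_G$ in equal steps shorter than $\psi(\theta_0)$.
\end{proof}

Set $N_g=\lceil n^{\theta_g}\rceil$ and $R=\lceil N_0\ln n\rceil$.

\subsection{Boolean CSPs}

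Choose a label $y_0$ and a set $T$ of size $t$ with $\widehat{P_{y_0}}(T)\ne0$. After reordering positions, $T=[t]$. Let $\epsilon=\nu(y_0)|\widehat{P_{y_0}}(T)|$.

We turn each sample into a \emph{reduced sample} $(i_1,\dots,i_t,b)$. It consists of the first $t$ indices and a random sign $b$ with
\[
\E[b\mid y]=\operatorname{sign}(\widehat{P_{y_0}}(T))\cdot\big(\one[y=y_0]-\nu(y_0)\big).
\]
In the \no{} case, $b$ is uniform and independent of the indices.

In the \yes{} case, $|\sum_ix_i|\le n^{2/3}$ with probability $1-o(1)$. Fix such an $x$. Given $i_1,\dots,i_t$, the other $k-t$ bits of $x_S$ are within $o(1)$ of uniform in total variation. Averaging $P_{y_0}$ over them leaves only the term $T=[t]$. Hence, uniformly in the indices,
\begin{equation}\label{eq:bias}
\E[b\cdot x_{i_1}\cdots x_{i_t}\mid i_1,\dots,i_t]=\epsilon+o(1).
\end{equation}

Define positive constants $\beta_0=1$, $\beta_{g+1}=\epsilon\beta_g^{t-1}$ and $\beta=\epsilon\beta_G^t$. Algorithm~\ref{alg:grow} stores, for each $u$ in the $g$-th watched set $U_g$, a signed monomial $\phi_{g,u}$ in the core variables. This monomial is its guess for $x_u$.

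\begin{algorithm}[H]
\caption{\textsf{Grow-and-Test}}\label{alg:grow}
\begin{algorithmic}[1]
\State Let $U_0=[N_0]$, and let $\phi_{0,u}(z)=z_u$ for $u\in U_0$.
\For{$g=0,\dots,G-1$}
\State Set $U_{g+1}\gets\emptyset$.
\While{$|U_{g+1}|<N_{g+1}$}
\State Read a reduced sample $(i_1,\dots,i_t,b)$.
\If{$i_1,\dots,i_{t-1}\in U_g$ and $i_t\notin U_g\cup U_{g+1}$}
\State Add $i_t$ to $U_{g+1}$ and store $\phi_{g+1,i_t}=b\prod_{j<t}\phi_{g,i_j}$.
\EndIf
\EndWhile
\EndFor
\State For each of the next $R$ reduced samples with $i_1,\dots,i_t\in U_G$, store $b\prod_{j\le t}\phi_{G,i_j}$.
\State Accept if some $z\in\{\pm1\}^{U_0}$ gives these $R$ monomials average value at least $\beta/2$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:alg} for Boolean CSPs]
Every stored monomial has degree at most $t(t-1)^G=O(1)$. So the space is $O(N_G\log n)\le n^\sigma$.

Phase $g$ uses a sample with probability $\Theta((N_g/n)^{t-1})$, and the last phase uses one with probability $\Theta((N_G/n)^t)$. By Lemma~\ref{lem:params}, the expected number of samples read is $o(n^\mu)$. Stopping after $n^\mu$ samples therefore changes the outcome with probability $o(1)$.

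\paragraph{The \no{} case.} Condition on everything except the $R$ signs $b$ of the last phase. For each $z$, the $R$ values are independent uniform signs. A union bound over $z$ shows that the algorithm accepts with probability at most $2^{N_0+1}\exp(-\beta^2R/32)=o(1)$.

\paragraph{The \yes{} case.} Let $\xi_{g,u}=x_u\phi_{g,u}(x_{U_0})$, and let $\bar\xi_g$ be its average over $u\in U_g$. Thus $\bar\xi_0=1$. A sample used in phase $g$ produces
\[
\xi_{g+1,i_t}=(b\,x_{i_1}\cdots x_{i_t})\prod_{j<t}\xi_{g,i_j}.
\]
Given the past and the fact that the sample is used, $(i_1,\dots,i_{t-1})$ is a uniform tuple of distinct elements of $U_g$. By \eqref{eq:bias}, the conditional mean of $\xi_{g+1,i_t}$ is $\epsilon\bar\xi_g^{\,t-1}+o(1)$.

Azuma--Hoeffding and induction give $\bar\xi_g=\beta_g+o(1)$ for all $g$, with probability $1-o(1)$. In the same way, the $R$ final monomials have average $\beta+o(1)$ at $z=x_{U_0}$, with probability $1-o(1)$. So the algorithm accepts.
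\end{proof}

\subsection{Linear equations}

\begin{proof}[Proof of Theorem~\ref{thm:alg} for $\lin_{t,q}$]
Run Algorithm~\ref{alg:grow} with affine functions in place of monomials. In the growth phases, skip samples with $a_t=0$ and store
\[
\phi_{g+1,i_t}=a_t^{-1}\Big(b-\sum_{j<t}a_j\phi_{g,i_j}\Big).
\]
In the last phase, store the equations $\sum_ja_j\phi_{G,i_j}(z)=b$, and accept if they have a common solution.

Each stored object involves $O(1)$ core variables, so the space is $O(N_G\log n)$ words. The expected number of samples at most doubles. In the \yes{} case $x_{U_0}$ is a solution. In the \no{} case a solution exists with probability at most $q^{N_0-R}=o(1)$.
\end{proof}

\section{Lower bounds for Boolean planted CSPs}\label{sec:lb}

\begin{theorem}\label{thm:lb}
For every planted CSP of complexity $t\ge2$ there is a constant $C$ with the following property. Consider an algorithm with $m$ samples and $s$ bits, where $k\le s\le n/C$.
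\begin{enumerate}
\item Its advantage is at most $C\sqrt{m(s/n)^t}$.
\item If $s\ge\sqrt n$ and $m\le n(n/s)^{t-2}/C$, its advantage is at most $C\sqrt{m/n^{t/2}}$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:intro-lb} follows from the first part when $s\le\sqrt n$. When $s\ge\sqrt n$ it follows from the second part, because then $n(n/s)^{t-2}\le n^{t/2}$.

\subsection{Truncated likelihoods}

Fix a deterministic algorithm, and let $Q_\tau(v)=\Pr_{\no}[M_\tau=v]$. States with $Q_\tau(v)=0$ never occur in either case, and we omit them.

We define functions $g_{\tau,v}:\{\pm1\}^n\to[0,1]$, starting from $g_{0,M_0}\equiv1$. Given the functions at time $\tau$, let
\[
\tilde g_{\tau+1,v'}(x)=\sum_v\E_{S,\,y\sim\nu}\Big[\one[\delta_\tau(v,S,y)=v']\ g_{\tau,v}(x)\,(1+P_y(x_S))\Big].
\]
If the mean of $\tilde g_{\tau+1,v'}$ exceeds $2Q_{\tau+1}(v')$, multiply it by the constant that makes its mean $2Q_{\tau+1}(v')$. Otherwise leave it unchanged. The result is $g_{\tau+1,v'}$.

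Write $p_\tau(v)=\E_xg_{\tau,v}(x)$. By induction,
\[
0\le g_{\tau,v}(x)\le\Pr_{\yes}[M_\tau=v\mid x]\qquad\text{and}\qquad p_\tau(v)\le2Q_\tau(v).
\]
The quantities we follow are the Fourier weights
\[
W_\tau(A)=\sum_v\frac{\widehat{g_{\tau,v}}(A)^2}{Q_\tau(v)},\qquad W_{\tau,\ell}=\sum_{|A|=\ell}W_\tau(A).
\]
The space bound enters only through the next lemma.

\begin{lemma}\label{lem:cap}
We have $W_{\tau,0}\le4$, and $W_{\tau,\ell}\le4(4s/\ell)^\ell$ for $1\le\ell\le s$.
\end{lemma}

\begin{proof}
The first claim follows from $p_\tau\le2Q_\tau$. For the second, let $\rho=\ell/s$. Since $0\le g_{\tau,v}\le1$,
\[
\|g_{\tau,v}\|_{1+\rho}^2\le p_\tau(v)^{2/(1+\rho)}\le4Q_\tau(v)^{2/(1+\rho)}.
\]
By Lemma~\ref{lem:hc}, and by concavity over the at most $2^s$ states,
\[
\rho^\ell W_{\tau,\ell}\le4\sum_vQ_\tau(v)^{\frac{1-\rho}{1+\rho}}\le4\cdot2^{\frac{2\rho s}{1+\rho}}\le4\cdot4^\ell.\qedhere
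\]
\end{proof}

\subsection{The effect of one random hyperedge}

Let $\kappa=\E_{y\sim\nu}\|P_y\|_2^2$, a constant.\begin{lemma}\label{lem:step}
For every $A\subseteq[n]$,
\begin{equation}\label{eq:step}
W_{\tau+1}(A)\le W_\tau(A)+\kappa\sum_{T\subseteq[k],\,|T|\ge t}\E_SW_\tau(A\triangle S_T).
\end{equation}
Moreover, the advantage is at most $\sqrt\Delta$, where
\[
\Delta=\kappa\sum_{\tau<m}\sum_{j=t}^k\binom kj\frac{W_{\tau,j}}{\binom nj}.
\]
\end{lemma}

\begin{proof}
For any real function $\varphi(v,S,y)$, Cauchy--Schwarz gives
\begin{equation}\label{eq:merge}
\sum_{v'}\frac{\big(\sum_v\E_{S,y}\big[\one[\delta_\tau(v,S,y)=v']\,\varphi(v,S,y)\big]\big)^2}{Q_{\tau+1}(v')}
\le\sum_v\frac{\E_{S,y}\varphi(v,S,y)^2}{Q_\tau(v)},
\end{equation}
because $Q_{\tau+1}(v')=\sum_vQ_\tau(v)\Pr_{S,y}[\delta_\tau(v,S,y)=v']$. Here and below $y\sim\nu$.

Take $\varphi=\widehat{g_{\tau,v}}(A)+\varphi_1$, where
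\[
\varphi_1=\sum_{|T|\ge t}\widehat{P_y}(T)\,\widehat{g_{\tau,v}}(A\triangle S_T).
\]
The numerators on the left of \eqref{eq:merge} are then the squared coefficients of $\tilde g_{\tau+1,v'}$ at $A$. On the right, the cross term vanishes because $\E_y\varphi_1=0$. Also,
\[
\E_y\varphi_1^2\le\kappa\sum_{|T|\ge t}\widehat{g_{\tau,v}}(A\triangle S_T)^2.
\]
Scaling down only shrinks coefficients, so \eqref{eq:step} follows.

Now let $X_\tau=\sum_v(p_\tau(v)-Q_\tau(v))^2/Q_\tau(v)$, so that $X_0=0$. Repeat the argument with $A=\emptyset$ and $\varphi=p_\tau(v)-Q_\tau(v)+\varphi_1$. It shows that, before scaling, step $\tau$ increases $X$ by at most the $\tau$-th term of $\Delta$. This part of the step preserves the total mass $\sum_vp(v)$.

Scaling a state from mean $p>2Q$ to mean $2Q$ removes mass $p-2Q$. It decreases $X$ by $p(p-2Q)/Q\ge2(p-2Q)$. Hence $X_m+2\Lambda\le\Delta$, where $\Lambda=1-\sum_vp_m(v)$ is the total mass removed. Therefore
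\[
\sum_v\big|\Pr_{\yes}[M_m=v]-Q_m(v)\big|\le\Lambda+\sqrt{X_m}\le\Delta/2+\sqrt\Delta.
\]
The advantage is at most half of this and at most $1$, so it is at most $\sqrt\Delta$.
\end{proof}

\subsection{Bounding the low levels}

When $s\ge\sqrt n$, the next lemma improves on Lemma~\ref{lem:cap} at the levels below $16s^2/n$. Put $u_0=1$ and $u_\ell=(n/\ell)^{\ell/2}$ for $\ell\ge1$.

\begin{lemma}\label{lem:low}
Under the hypotheses of the second part of Theorem~\ref{thm:lb}, with $C$ large enough,
\[
W_{\tau,\ell}\le4e^{\ell\tau/m}u_\ell\qquad\text{for all }0\le\ell\le s\text{ and }0\le\tau\le m.
\]
\end{lemma}

\begin{proof}
Let $\ell_0=16s^2/n$. Since $\sqrt n\le s\le n/C$, we have $s\ge C$ and $\ell_0\le16s/C$. So $\ell_0+k\le s$ for large $C$. For $\ell=0$ and for $\ell_0\le\ell\le s$, Lemma~\ref{lem:cap} already gives $W_{\tau,\ell}\le4u_\ell$.

For $1\le\ell<\ell_0$ we use induction on $\tau$, starting from $W_{0,\ell}=0$. Fix $T$ of size $j$ and a set $A'$ of size $\ell'$. The event $|A'\triangle S_T|=\ell$ requires $|A'\cap S_T|=i$, where $\ell'=\ell+2i-j$. Its probability is at most $\binom ji(\ell'/n)^i$. Summing \eqref{eq:step} over $|A|=\ell$ gives
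\begin{equation}\label{eq:levels}
W_{\tau+1,\ell}-W_{\tau,\ell}\le\kappa\sum_{j=t}^k\sum_{i=0}^j\binom kj\binom ji\Big(\frac{\ell'}n\Big)^iW_{\tau,\ell'},\qquad\ell'=\ell+2i-j.
\end{equation}
Terms with $\ell'<0$ are omitted, and $0^0=1$. Every $\ell'$ here is at most $s$, so the inductive bound applies to it.

We have $(\ell/\ell')^{\ell'}\le e^{\ell-\ell'}\le e^k$, and so $u_{\ell'}\le e^{k/2}(n/\ell)^{\ell'/2}$. This also holds for $\ell'=0$. Using $\ell'\le(k+1)\ell$, we get
\[
\Big(\frac{\ell'}n\Big)^i\,\frac{u_{\ell'}}{u_\ell}\le e^{k/2}(k+1)^k\Big(\frac\ell n\Big)^{j/2}\le e^{k/2}(k+1)^k\Big(\frac\ell n\Big)^{t/2}.
\]
Also $e^{\ell'\tau/m}\le e^ke^{\ell\tau/m}$. Thus the right side of \eqref{eq:levels} is at most $K(\ell/n)^{t/2}\cdot4e^{\ell\tau/m}u_\ell$, where $K=\kappa3^ke^{3k/2}(k+1)^k$.

Finally, if $C\ge4^{t-2}K$, then
\[
K\Big(\frac\ell n\Big)^{t/2}\le K\,\frac\ell n\Big(\frac{4s}n\Big)^{t-2}\le\frac\ell m.
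\]
Since $1+\ell/m\le e^{\ell/m}$, the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
We use $\binom nj\ge(n/j)^j$. Lemma~\ref{lem:cap} gives $W_{\tau,j}/\binom nj\le4(4s/n)^j$, so $\Delta=O(m(s/n)^t)$. Under the hypotheses of the second part, Lemma~\ref{lem:low} gives $W_{\tau,j}/\binom nj\le4e^j(j/n)^{j/2}$, so $\Delta=O(m/n^{t/2})$. Both claims now follow from Lemma~\ref{lem:step}.
\end{proof}

\section{Lower bounds over large fields}\label{sec:field}

\begin{theorem}\label{thm:field}
Let $t\ge2$, $\sigma\in(0,1)$ and $0<\mu<\mu^*(\sigma)$, and suppose $\log_2q\ge n^{t+1}$. Every algorithm for $\lin_{t,q}$ with $s=n^\sigma$ words and $m=\lfloor n^\mu\rfloor$ samples has advantage $o(1)$.
\end{theorem}

Fix a deterministic algorithm. Probabilities refer to the \yes{} case unless stated otherwise. The tuples of the samples are $S_1,\dots,S_m$.

\subsection{Properties of the random hypergraph}

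Let $\ins_\tau(V)$ be the number of $j\le\tau$ with $S_j\subseteq V$. The following lemma is proved in Section~\ref{sec:hyper}. It is the only place where we use the exact form of $\mu^*$.

\begin{lemma}\label{lem:expand}
There are a constant $\gamma\in(0,1/10]$, an integer $c=c(n)$ and a real number $D=D(n)$ such that $4/5\le D\le c$ and $m(s/n)^t=o(D)$, and the following holds with $\alpha=1-\gamma$. With probability $1-o(1)$, every $V$ with $|V|\le c$ satisfies
\begin{align}
\alpha|V|-\ins_m(V)&\ge\gamma|V|,\label{eq:E1}\\
\alpha|V|-\ins_m(V)+\alpha j&\ge D+1\quad\text{for every integer }j>c-|V|.\label{eq:E2}
\end{align}
\end{lemma}

Define
\[
f_\tau(V)=\min\{\alpha|V'|-\ins_\tau(V'):V'\supseteq V,\ |V'|\le c\},
\]
with $f_\tau(V)=\infty$ if $|V|>c$. Informally, $f_\tau(V)$ counts the degrees of freedom of $V$ that survive all the equations in any small set containing it. Directly from the definition,
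\begin{equation}\label{eq:f}
f_{\tau+1}(V)\le\min\{f_\tau(V),\ f_\tau(V\cup S_{\tau+1})-1\}.
\end{equation}

\subsection{The entropy of sets of variables}

The analysis uses a flag $F_\tau$, which records whether every sample so far was unpredictable. Set $F_0=1$ and define recursively
\[
C_\tau=(S_1,\dots,S_\tau,M_\tau,F_\tau),\qquad h_\tau(V)=\imath(x_V\mid C_\tau),\qquad F_{\tau+1}=F_\tau\cdot\one[h_\tau(S_{\tau+1})\ge1+\gamma].
\]
The set function $h_\tau$ is determined by $(x,C_\tau)$. It is monotone and has $h_\tau(\emptyset)=0$. The next tuple and its coefficients are independent of $(x,C_\tau)$.

Let $\eta=4n/\log_2q$. Then $q^{-\eta}=16^{-n}$. Since $\mu<t$, we also have $m\eta=o(1)$ and $n\eta=o(1)$.

\begin{lemma}\label{lem:typical}
With probability $1-o(1)$, the following hold for all $\tau<m$, all $V$, all $A\subseteq B$ and all $O$ disjoint from $B$:
\begin{align}
h_\tau(V)&\ge|V|-s-2\eta,\label{eq:H1}\\
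h_\tau(A\cup O)-h_\tau(A)&\ge h_\tau(B\cup O)-h_\tau(B)-\eta,\label{eq:H2}\\
h_{\tau+1}(V)&\ge\min\{h_\tau(V),\ h_\tau(V\cup S_{\tau+1})-1\}-5\eta.\label{eq:H3}
\end{align}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:point} $O(m4^n)$ times, so all the applications succeed with probability $1-o(1)$.

The pair $(M_\tau,F_\tau)$ takes at most $2q^s$ values, and $x$ is independent of the tuples. Part 2 of that lemma and \eqref{eq:bayes} therefore give \eqref{eq:H1}. Inequality \eqref{eq:H2} is part 1 with $Y=x_O$, $Z=(C_\tau,x_A)$ and $Z'=(C_\tau,x_B)$.

For \eqref{eq:H3}, write the next sample as $(S,a,b)$ and put $Z=(C_\tau,S,a)$. Then $C_{\tau+1}$ is a function of $(Z,b,F_{\tau+1})$. By part 1, then \eqref{eq:bayes}, then part 2,
\begin{align*}
h_{\tau+1}(V)&\ge\imath(x_V\mid Z,b,F_{\tau+1})-\eta\\
&=h_\tau(V)+\imath(b,F_{\tau+1}\mid Z,x_V)-\imath(b,F_{\tau+1}\mid Z)-\eta\\
&\ge h_\tau(V)+\imath(b\mid Z,x_V)-1-3\eta.
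\end{align*}
Part 3 gives $\imath(b\mid Z,x_V)\ge\min\{1,\ h_\tau(V\cup S)-h_\tau(V)\}-2\eta$, which completes the proof.
\end{proof}

\subsection{Closing samples are rare}

The \emph{watched set} $U_\tau$ is a minimizer of $h_\tau(U)-\alpha|U|$ over $U\subseteq[n]$, with ties broken by a fixed rule. Minimality gives
\begin{equation}\label{eq:fresh}
h_\tau(U_\tau)\le\alpha|U_\tau|,\qquad h_\tau(U_\tau\cup O)-h_\tau(U_\tau)\ge\alpha|O|\quad\text{for }O\cap U_\tau=\emptyset.
\end{equation}
We measure the extent to which the next sample is closing by
\[
\lambda_{\tau+1}=\max\{0,\ 1-h_\tau(U_\tau\cup S_{\tau+1})+h_\tau(U_\tau)\}.
\]
Let $L_\tau=\lambda_1+\dots+\lambda_\tau$.

\begin{lemma}\label{lem:closing}
With probability $1-o(1)$, we have $L_m\le D/2$.
\end{lemma}

\begin{proof}
Fix a value of $(x,C_\tau)$ for which \eqref{eq:H1} and \eqref{eq:H2} hold at time $\tau$, and drop the subscript $\tau$. By \eqref{eq:H1} and \eqref{eq:fresh}, $|U|\le2s/\gamma$.

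For $u\notin U$, let $d_u=\max\{0,\ 1-h(U\cup\{u\})+h(U)\}$, and let $O=\{u:d_u>0\}$. Add the elements of $O$ to $U$ one at a time and apply \eqref{eq:H2} to each. Then use \eqref{eq:H1} and $h(U)\le|U|$. This gives
\[
\sum_ud_u\le|O|-h(U\cup O)+h(U)+n\eta\le s+2\eta+n\eta\le2s.
\]

Now draw the next tuple $S$. If $S\subseteq U$, then $\lambda=1$. If $S\setminus U=\{u\}$, then $\lambda=d_u$. If $|S\setminus U|\ge2$, then $\lambda=0$ by \eqref{eq:fresh}, since $2\alpha\ge1$. Hence
\[
\E_S\lambda=O\Big(\Big(\frac{|U|}n\Big)^t+\Big(\frac{|U|}n\Big)^{t-1}\cdot\frac1n\sum_ud_u\Big)=O((s/n)^t).
\]
So the sum of $\lambda_{\tau+1}$ over those $\tau$ at which \eqref{eq:H1} and \eqref{eq:H2} hold has mean $O(m(s/n)^t)=o(D)$. Markov's inequality and Lemma~\ref{lem:typical} finish the proof.
\end{proof}

\subsection{Every sample is unpredictable}

\begin{lemma}\label{lem:flag}
We have $\Pr[F_m=0]=o(1)$.
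\end{lemma}

\begin{proof}
Assume that the conclusions of Lemmas~\ref{lem:expand}, \ref{lem:typical} and \ref{lem:closing} hold. We show by induction on $\tau$ that
\begin{equation}\label{eq:inv}
h_\tau(V)\ge\min\{D-L_\tau,\ f_\tau(V)\}-6\eta\tau\qquad\text{for all }V.
\end{equation}
At $\tau=0$ we have $h_0(V)=|V|$. This is at least $f_0(V)$ if $|V|\le c$, and at least $D$ otherwise.

Suppose \eqref{eq:inv} holds at time $\tau<m$, and write $S=S_{\tau+1}$ and $U=U_\tau$. The main step is that sets containing $S$ obey a stronger bound:
\begin{equation}\label{eq:key}
h_\tau(X)\ge\min\{D+1-L_{\tau+1},\ f_\tau(X)\}-6\eta\tau-\eta\qquad\text{for all }X\supseteq S.
\end{equation}

To prove it, let $A=X\cap U$, $O=X\setminus U$ and $\omega=h_\tau(U\cup O)-h_\tau(U)$. By \eqref{eq:H2},
\[
h_\tau(X)\ge h_\tau(A)+\omega-\eta.
\]
We have $\omega\ge\alpha|O|$ by \eqref{eq:fresh}. We also have $\omega\ge1-\lambda_{\tau+1}$, because $U\cup O\supseteq U\cup S$. Now apply \eqref{eq:inv} to $A$. There are two cases.
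\begin{itemize}
\item The minimum is $D-L_\tau$. Adding $\omega\ge1-\lambda_{\tau+1}$ gives $D+1-L_{\tau+1}$, as required.
\item The minimum is $\alpha|V'|-\ins_\tau(V')$ for some $V'\supseteq A$ with $|V'|\le c$. Adding $\omega$ gives at least $\alpha|V'|-\ins_\tau(V')+\alpha|O|$. If $|V'|+|O|\le c$, this is at least $f_\tau(X)$, since $V'\cup O\supseteq X$. Otherwise it is at least $D+1$, by \eqref{eq:E2}.
\end{itemize}
This proves \eqref{eq:key}.

In \eqref{eq:H3}, bound $h_\tau(V)$ by \eqref{eq:inv} and bound $h_\tau(V\cup S)$ by \eqref{eq:key}. Together with \eqref{eq:f}, this gives \eqref{eq:inv} at time $\tau+1$ and completes the induction.

Finally, take $X=S$ in \eqref{eq:key}. Every $V'\supseteq S$ has $\ins_m(V')\ge\ins_\tau(V')+1$, so \eqref{eq:E1} gives $f_\tau(S)\ge1+\gamma t\ge1+2\gamma$. Also $D+1-L_{\tau+1}\ge1+D/2\ge1+2\gamma$. Since $m\eta=o(1)$, we get $h_\tau(S)\ge1+\gamma$ for every $\tau<m$ once $n$ is large. So $F_m=1$.
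\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Let $Q_\tau$ be the law of $(S_1,\dots,S_\tau,M_\tau)$ in the \no{} case. Let $p_\tau$ be its law in the \yes{} case, restricted to the event $F_\tau=1$ and not renormalized. Let $K_\tau$ be the Markov kernel that feeds the algorithm one \no{} sample, so that $Q_{\tau+1}=K_\tau Q_\tau$.

Condition on a value of $C_\tau$ with $F_\tau=1$, and on $S=S_{\tau+1}$. Let $\pi$ be the conditional law of $x_S$. Then $F_{\tau+1}=1$ exactly when $\pi(x_S)\le q^{-1-\gamma}$. Let $w$ be the conditional probability of this event.

By Lemma~\ref{lem:lhl}, the law of $(a,b)$ restricted to this event is within $(1-w)+q^{-\gamma/2}$ of uniform in $\ell_1$. Averaging over $C_\tau$ and $S$,
\[
\|p_{\tau+1}-K_\tau p_\tau\|_1\le\Pr[F_\tau=1,\ F_{\tau+1}=0]+q^{-\gamma/2}.
\]
Markov kernels do not increase $\ell_1$ distance, so $\|p_m-Q_m\|_1\le\Pr[F_m=0]+mq^{-\gamma/2}$. The advantage is therefore at most $2\Pr[F_m=0]+mq^{-\gamma/2}$, which is $o(1)$ by Lemma~\ref{lem:flag}.
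\end{proof}

\section{Hypergraph analysis}\label{sec:hyper}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Let $\theta'=\mu-t(1-\sigma)$, so that $m(s/n)^t\le n^{\theta'}$. The two cases below correspond to the two terms of $\mu^*$.

\paragraph{The case $\theta'<0$.} Take $\gamma=1/10$, $c=t-1$ and $D=\alpha t-1$. Then $4/5\le D\le c$ and $m(s/n)^t=o(1)$. A set of size at most $c$ contains no tuple, so \eqref{eq:E1} and \eqref{eq:E2} always hold.

\paragraph{The case $\theta'\ge0$.} Here $\mu<\mu^*(\sigma)$ forces $(t-1)(\mu-1)<t(t-2)(1-\sigma)$. Equivalently, $(t-2)\theta'<t-1-\mu$. Choose $\theta>\theta'$ such that
\[
\zeta=t-1-\mu-(t-2)\theta>0.
\]
Take $c=\lfloor n^\theta\rfloor$, $\gamma=\min\{1/10,\zeta/8\}$ and $D=\gamma c-1$. For large $n$, these satisfy the size requirements of the lemma. Inequality \eqref{eq:E2} follows from \eqref{eq:E1}, because $\alpha\ge\gamma$.

It remains to prove \eqref{eq:E1}. A set of size $v$ violates it only if $v\ge t$ and the set contains at least $j=\lfloor(1-2\gamma)v\rfloor+1\ge v/2$ tuples. For a fixed set of size $v\le c$, this has probability at most
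\[
\binom mj\Big(\frac vn\Big)^{tj}\le\Big(2e\cdot\frac vn\cdot\frac{mv^{t-2}}{n^{t-1}}\Big)^j\le\Big(2e\cdot\frac vn\cdot n^{-\zeta}\Big)^{(1-2\gamma)v}.
\]
There are at most $(en/v)^v$ sets of size $v$. So the total failure probability is at most
\[
\sum_{v\ge1}\big(2e^2n^{2\gamma-\zeta/2}\big)^v\le\sum_{v\ge1}\big(2e^2n^{-\zeta/4}\big)^v=o(1).\qedhere
\]
\end{proof}

\end{document}
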